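\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}

\title{Stable ergodicity and dominated splittings\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dominated splitting is necessary for the stable ergodicity of a volume-preserving diffeomorphism. We prove that in dimension three it is also sufficient, on a $C^1$-open and dense set: every conservative diffeomorphism with a dominated splitting is approximated by stably Bernoulli ones. This settles the three-dimensional case of a conjecture of Avila, Crovisier and Wilkinson. The same holds in any dimension when there is a uniformly contracted bundle of codimension two. The main tool is a conservative perturbation, supported in many small balls, after which one can prescribe the tangent dynamics along the past of a point in each strong stable leaf.
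\end{abstract}

\section{Introduction}

A basic problem of conservative dynamics is to decide when ergodicity survives perturbation. In the $C^1$-topology, half of the answer comes from periodic orbits. If there is no dominated splitting, one can modify the tangent dynamics along a long periodic orbit, linearize, and obtain a small invariant open set. See \cite{BDP,AM,A}, and the paper of Buzzi, Crovisier and Fisher \cite{BCF} for the conservative tools in their local form. This text is about the other half.

Let $M$ be a closed connected manifold of dimension $d\geq3$ with a smooth volume $m$, and let $\Diff^1_m(M)$ be the space of $C^1$-diffeomorphisms preserving $m$. A non-trivial continuous invariant splitting $TM=E\oplus F$ is \emph{dominated} if, for some $n\geq 1$, one has $\|Df^nu\|\leq\frac12\|Df^nv\|$ for all unit vectors $u\in E(x)$, $v\in F(x)$ and all $x\in M$. A diffeomorphism is \emph{stably ergodic} (resp.\ \emph{stably Bernoulli}) if it has a neighborhood in $\Diff^1_m(M)$ in which every $C^2$ element is ergodic (resp.\ Bernoulli) for $m$. These conditions are open. They are not vacuous, since smooth diffeomorphisms are dense in $\Diff^1_m(M)$ by \cite{A}.

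\paragraph{\it The partially hyperbolic case.}
Suppose that there are both a uniformly contracted and a uniformly expanded bundle. Accessibility is then $C^1$-open and dense \cite{DW}. The $C^1$-density of stable ergodicity was proved for center dimension one in \cite{BMVW}, for center dimension two in \cite{RRTU}, and in general by Avila, Crovisier and Wilkinson \cite{ACW2}. Recently Crovisier and Potrie \cite{CP} obtained robust minimality of the strong foliations for center dimension one. These works use both strong foliations.

\paragraph{\it The dominated case.}
Stable ergodicity does not require partial hyperbolicity \cite{BV,T}. A $C^1$-generic diffeomorphism with a dominated splitting is ergodic \cite{ACW1}. For nearby smooth maps, however, genericity only provides an ergodic component of large measure. Avila, Crovisier and Wilkinson have conjectured that stable ergodicity is $C^1$-dense among the diffeomorphisms with a dominated splitting; see \cite{ACW1,ACW2} and the earlier questions in \cite{DW}.

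In dimension three, N\'u\~nez and Rodriguez Hertz \cite{NR} conjectured that a generic diffeomorphism with positive metric entropy is stably Bernoulli, and proved it assuming the minimality of a strong foliation. Other classes were treated under additional hypotheses in \cite{O,NOR}.

\paragraph{\it Results.}
We prove the conjecture in dimension three.

\begin{theorem}\label{t.main}
If $\dim M=3$, the set of diffeomorphisms in $\Diff^1_m(M)$ having a dominated splitting contains an open and dense subset of stably Bernoulli diffeomorphisms.
\end{theorem}

The argument applies in any dimension to the following class.

\begin{theorem}\label{t.codim}
Let $\cD\subset\Diff^1_m(M)$ be the open set of diffeomorphisms having a dominated splitting $E\oplus F$ with $E$ uniformly contracted and $\dim F=2$. Then $\cD$ contains an open and dense subset of stably Bernoulli diffeomorphisms.
\end{theorem}

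The plane field $F$ need not be uniformly expanded, and need not contain any invariant line field.

\paragraph{\it Consequences.}
Together with \cite{AM,ACW1}, Theorem~\ref{t.main} gives the following description.

\begin{corollary}\label{c.main}
Assume $\dim M=3$.
\begin{itemize}
\item[--] The stably ergodic diffeomorphisms, the stably Bernoulli diffeomorphisms and the diffeomorphisms with a dominated splitting have the same closure in $\Diff^1_m(M)$.
\item[--] For a generic $f\in\Diff^1_m(M)$, either all the Lyapunov exponents vanish almost everywhere, or $f$ is stably Bernoulli.
\end{itemize}
\end{corollary}

\paragraph{\it The method.}
We fix a periodic orbit with a two-dimensional unstable manifold, and consider the union $B$ of the strong stable leaves that miss this manifold. By the Hopf argument it is enough to show that $B$ robustly has zero volume. Generically, $B$ contains no periodic point. The rest of the proof has three parts.
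\begin{itemize}
\item[--] If $B$ has positive volume, then it contains a continuum of definite size transverse to the leaves (Proposition~\ref{p.volume}).
\item[--] We modify the derivative along $F$ in many small balls. In each leaf of $B$ one can then select points whose backward orbits visit balls of prescribed types at prescribed times (Proposition~\ref{p.select}). Suitable prescriptions give uniformly hyperbolic pasts (Proposition~\ref{p.plan}).
\item[--] The unstable curves of these points, projected along the leaves, come in two different directions. One of them must cross the continuum. This forces a periodic point into $B$ (Theorem~\ref{t.periodic}).
\end{itemize}

Several ingredients have precedents. Selecting a hyperbolic half-orbit in each strong leaf is in the spirit of Property SH of Pujals and Sambarino \cite{PS}. Crossing unstable curves after projection is close to the $s$-transversality used in \cite{ACW3,CP}. Small supports with many disjoint iterates are used in \cite{DW}, and changing exponents by inserting small linear maps is the theme of \cite{BB,BCF}. Here there is no invariant unstable direction to start with, and it has to be produced by the selection.

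\paragraph{\it Comments and questions.}
We do not prove the conjecture in all dimensions: our crossing argument takes place in a plane. We do not show that $B$ is empty, so the generic minimality of the strong foliation is not settled here. Finally, the conclusion concerns the $C^2$ elements of a $C^1$-neighborhood. We do not know whether its other elements are transitive.

\section{Preliminaries}\label{s.prelim}

This section fixes the notation and collects the known results that we use.

\paragraph{Singular values.}
For an isomorphism $P$ between Euclidean planes, $\sigma_1(P)\geq\sigma_2(P)$ are the singular values. We choose a unit linear form $\xi(P)$ on the source and a unit vector $e(P)$ in the target such that
\begin{equation}\label{e.svd}
Pv=\sigma_1(P)\,\xi(P)(v)\,e(P)+v',\qquad v'\perp e(P),\quad \|v'\|\leq\sigma_2(P)\|v\|.
\end{equation}

\paragraph{Contracted bundles of codimension two.}
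Let $f\in\cD$. The bundle $E$ is tangent to the strong stable foliation, whose leaves are simply called \emph{leaves}. A set is \emph{saturated} if it is a union of leaves. A \emph{leaf disk} is a closed ball in a leaf. An ergodic measure is \emph{expanding} if its two Lyapunov exponents along $F$ are positive.

Take an adapted norm on $E$ and rescale a norm on $F$. This gives a continuous Riemannian metric with volume $m$, for which $E\perp F$, and constants $C,\chi>0$ such that
\begin{equation}\label{e.rates}
\|Df|E\|\leq e^{-\chi},\quad |\det Df|F|\geq e^{\chi},\quad
\frac{\|Df^n|E(x)\|}{\sigma_2(Df^n|F(x))}\leq Ce^{-\chi n}.
\end{equation}
We fix a small neighborhood $\cU\subset\cD$ of $f$. After adjusting the constants, each $g\in\cU$ has a splitting $E_g\oplus F_g$ that satisfies \eqref{e.rates} and makes an angle less than $1/100$ with $E\oplus F$. Let $L\geq2$ bound $\|Dg^{\pm1}\|$ on $\cU$. The letter $C$ will denote various constants that depend only on $f$ and $\cU$.

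\paragraph{Transverse continua.}
An auxiliary exponential map allows us to speak of the vector joining two nearby points. A small continuum is \emph{transverse} if every vector $v$ joining two of its points satisfies $\|v_E\|\leq\|v_F\|$. We fix $\Delta>0$ small enough that the following hold for all $g\in\cU$.
\begin{itemize}
\item[(T1)] If a continuum and all its backward iterates have diameter at most $L\Delta$, then it is transverse.
\item[(T2)] For all $x$ and $n$, the set of points $y$ with $d(g^ix,g^iy)\leq3\Delta$ for $0\leq i\leq n$ has volume at most $Ce^{-\chi n}$.
\end{itemize}
For (T1), a vector outside the cone $\|v_E\|\leq\|v_F\|$ grows exponentially under backward iteration as long as the two orbits remain close. For (T2), slice the set by disks parallel to $F(x)$. The invariance of cones shows that $g^n$ maps each slice into a Lipschitz graph of bounded area, while it multiplies areas by at least $e^{\chi n}/C$.

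\paragraph{Hyperbolicity.}
We use two consequences of shadowing, for $g\in\cD$.
\begin{itemize}
\item[(H1)] If $\mu$ is an expanding measure, then some point of its support is a limit of periodic points having two-dimensional local unstable manifolds of uniform size.
\item[(H2)] Suppose that the $\alpha$-limit set of $x$ is hyperbolic, with a one-dimensional unstable bundle. Then $x$ has an unstable curve $W^u(x)$. Each compact arc of this curve is a uniform limit of arcs contained in unstable manifolds of periodic points.
\end{itemize}
For (H1), see \cite[Proposition 1.4]{C} and its proof. For (H2), the shadowing lemma shows that $x\in W^u(z)$ for a point $z$ in a slightly larger hyperbolic set. Replace the remote past of $z$ by a periodic loop built from one of its close returns, and shadow again. This approximates $z$, inside a fixed hyperbolic set, by points on unstable manifolds of periodic points. One concludes by the continuity of unstable manifolds.

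\paragraph{Generic properties.}
There is a residual set $\cR\subset\Diff^1_m(M)$, invariant under inversion, whose elements $g$ have the following properties.
\begin{itemize}
\item[(G1)] The periodic points are hyperbolic, and the stable and unstable manifolds of each periodic point are dense in $M$.
\item[(G2)] Either all the Lyapunov exponents vanish $m$-almost everywhere, or $g$ is ergodic and has a dominated splitting $TM=E^-\oplus E^+$ such that the exponents of $m$ are negative on $E^-$ and positive on $E^+$.
\item[(G3)] If $g\in\cD$ and $\cO$ is a periodic orbit with $\dim W^u(\cO)=2$, then the leaf of each periodic point meets $W^u(\cO)$.
\end{itemize}

Property (G2) is the main result of \cite{ACW1}. For (G1), the periodic orbits are hyperbolic \cite{R}, the homoclinic class of each of them is $M$ \cite{BC}, and $g$ is topologically mixing \cite{AC}. The closure of an invariant manifold of a periodic point thus has non-empty interior and is invariant under a transitive iterate, so it equals $M$.

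Property (G3) is a standard use of the conservative connecting lemma \cite{WX}. Let $y\neq q$ be a point in the leaf of a periodic point $q$. If $y\notin W^u(\cO)$, it is accumulated by $W^u(\cO)$ by (G1). A small perturbation supported near finitely many iterates of $y$ then puts a forward iterate of $y$ on $W^u(\cO)$, without changing its later orbit. The resulting intersection is transverse, hence persists, and a Baire argument concludes.

\section{The exceptional set}\label{s.exceptional}

In this section we reduce stable ergodicity to the absence of transverse continua in a compact saturated set.

\subsection{Volume and continua}

\begin{proposition}[Continua]\label{p.volume}
Let $g\in\cU$ be of class $C^2$. Every compact invariant set $Y$ with $m(Y)>0$ contains a transverse continuum of diameter $\Delta$.
\end{proposition}

\begin{proof}
By \eqref{e.rates}, almost every point has a positive exponent, hence a Pesin unstable manifold $W^u(x)$. By the Hopf argument and absolute continuity, for almost every $x\in Y$, almost every point of $W^u(x)$ belongs to $Y$. As $Y$ is closed, $W^u(x)\subset Y$.

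Suppose that one of these manifolds contains a compact arc $\Gamma$ of diameter larger than $\Delta$. Let $n\geq0$ be the largest integer such that $g^{-n}(\Gamma)$ has diameter at least $\Delta$. This diameter is at most $L\Delta$, so $g^{-n}(\Gamma)$ is transverse by (T1). A subarc of diameter $\Delta$ gives the conclusion.

Otherwise, $W^u(x)$ has diameter at most $\Delta$ for almost every $x\in Y$. Cover $M$ by open sets $U_1,\dots,U_s$ of diameter at most $\Delta$. Partition $Y$ according to the least $i$ such that $W^u(x)$ meets $U_i$. Modulo null sets, the atoms are unions of entire unstable manifolds and have diameter at most $3\Delta$.

By \cite[Theorem B]{LY}, the measurable unions of entire unstable manifolds form the Pinsker $\sigma$-algebra. Our partition therefore has zero entropy for the normalized restriction of $m$ to $Y$. By (T2) its entropy is at least $\chi$, a contradiction.
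\end{proof}

\subsection{Leaves that miss an unstable manifold}

Let $\cD^+\subset\cD$ be the open set of diffeomorphisms $f$ such that
$$\int\log\sigma_2(Df^n|F)\,dm>0\quad\text{for some }n\geq1.$$
In the rest of this section we fix $f\in\cD^+\cap\cR$. Some ergodic component of $m$ is expanding. By (H1), there is a periodic point $p$ with $\dim W^u(p)=2$; let $\cO$ be its orbit. We take $\cU\subset\cD^+$ small enough that $p$ and $\cO$ have hyperbolic continuations $p_g$ and $\cO_g$ for all $g\in\cU$.

\begin{definition}
The \emph{exceptional set} $B(g)$ of $g\in\cU$ is the set of points whose leaf does not meet $W^u(\cO_g)$.
\end{definition}

Any intersection of a leaf with $W^u(\cO_g)$ is transverse. Hence $B(g)$ is compact, invariant and saturated, and it depends upper semicontinuously on $g$.

\begin{lemma}\label{l.generic}
If $g\in\cU\cap\cR$, then $B(g)$ contains no periodic point and carries no expanding measure.
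\end{lemma}

\begin{proof}
The first claim is (G3). If $B(g)$ carried an expanding measure, then by (H1) one of its leaves would meet the unstable manifold of a periodic point $q$. Backward iteration would give $q\in B(g)$.
\end{proof}

Our perturbations will be much smaller in the $C^0$-topology than in the $C^1$-topology. We need the corresponding form of semicontinuity.

\begin{lemma}\label{l.C0}
Let $g_i\in\cU$ converge to $f$ uniformly on $M$, and in the $C^1$-topology on a neighborhood of $\cO$. Then any neighborhood of $B(f)$ contains $B(g_i)$ for all large $i$.
\end{lemma}

\begin{proof}
Each compact piece of $W^u(\cO)$ is a uniform limit of pieces of $W^u(\cO_{g_i})$. The same is true for leaves. Indeed, local leaves of the $g_i$ through points $x_i\to x$ are uniformly Lipschitz graphs. Any limit, together with all its forward iterates by $f$, is a graph tangent to a fixed narrow cone around $E$. By domination, this limit is the local leaf of $x$ for $f$.

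A transverse intersection between disks of complementary dimensions persists under uniformly small perturbations of both. So if $x_i\to x\notin B(f)$, then $x_i\notin B(g_i)$ for large $i$.
\end{proof}

\begin{proposition}[Criterion]\label{p.criterion}
Let $f'\in\cU\cap\cR$. If $B(f')$ contains no transverse continuum of diameter $\Delta$, then $f'$ is stably Bernoulli.
\end{proposition}

\begin{proof}
A Hausdorff limit of transverse continua of diameter $\Delta$ is again such a continuum. So the hypothesis remains true for every $g$ close to $f'$. If $g$ is $C^2$, Proposition~\ref{p.volume} gives $m(B(g))=0$.

There are $n\geq 1$ and $a>0$ such that $\int\log\sigma_2(Dg^n|F_g)\,dm>a$ for all $g$ close to $f'$. By the maximal ergodic theorem, a positive measure set of points $x$ satisfies
$$\prod_{i=1}^k\sigma_2\big(Dg^n|F_g(g^{-in}x)\big)\geq e^{ak/2}\quad\text{for all }k\geq1.$$
These points have two-dimensional unstable disks, of a radius independent of $g$ (see \cite{ABV}).

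The leaf $W^s(p_{f'})$ is dense by (G1). Hence, for $g$ close to $f'$, the leaf $W^s(p_g)$ crosses all these disks. It also crosses the local unstable manifold of each point of $\cO_g$. Equivalently, $W^u(p_g)$ crosses the stable manifold of each point of $\cO_g$. By the inclination lemma, any leaf that meets $W^u(\cO_g)$ then meets $W^u(p_g)$.

We now use \cite[Theorem A]{RRTU}. Consider a conservative $C^2$-diffeomorphism with a hyperbolic fixed point $p$. Let $\Lambda^s$ be the set of points whose Pesin stable manifold has a transverse intersection with $W^u(p)$, and define $\Lambda^u$ symmetrically. If both sets have positive volume, they coincide modulo a null set and form an ergodic component with non-zero exponents.

Apply this to $g^j$, where $j$ is any multiple of the period of $p_g$. The set $\Lambda^s$ has full measure and $\Lambda^u$ has positive measure. Thus all the iterates of $g$ are ergodic, with non-zero exponents. By Pesin's theorem \cite{P}, $g$ is Bernoulli.
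\end{proof}

\section{Perturbation of the cocycle on $F$}\label{s.cocycle}

Here and in the next two sections, $f$ is any element of $\cD$. We first study what can be achieved by inserting small linear maps in the cocycle $Df|F$.

\subsection{Types}

Choose a finite family of continuous sections $X$ of the bundle of traceless endomorphisms of $F$. We require that it spans each fiber and is invariant under $X\mapsto-X$. Given a small $\delta>0$, the sections $Z=\exp(\delta X)$ are called \emph{types}. They have determinant one, and $\|Z^{\pm1}\|\leq2$.

\begin{lemma}\label{l.types}
If $\delta$ is small, there is $\gamma\in(0,1)$ with the following property. For any $x\in M$, any linear form $\xi$ on $F(x)$ and any $v\in F(x)$, some type satisfies
$$|\xi(Z(x)v)|\geq|\xi(v)|+\gamma\|\xi\|\,\|v\|.$$
\end{lemma}

\begin{proof}
We may assume $\|\xi\|=\|v\|=1$ and $\xi(v)\geq0$. The form $X\mapsto\xi(Xv)$ is non-zero on $\mathfrak{sl}(2,\mathbb R)$. By compactness there is a constant $a>0$ such that $\xi(X(x)v)\geq2a$ for one of our sections. Then $\xi(Z(x)v)\geq\xi(v)+2a\delta-C\delta^2$, and we take $\gamma=a\delta$.
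\end{proof}

Let $P'$ be a linear map with target $F(x)$ and $P$ a linear map with source $F(x)$. Each of the inequalities
\begin{equation}\label{e.insert}
\|PZP'\|\geq\gamma\|P\|\,\|P'\|,\qquad \|PZP'\|\geq(1+\gamma)\|PP'\|
\end{equation}
can be achieved by a suitable type. To see this, apply the lemma to $\xi=\zeta\circ P$ and $v=P'u$, where $\zeta$ is a unit form and $u$ a unit vector. For the first inequality, choose $\zeta$ and $u$ realizing $\|P\|$ and $\|P'\|$. For the second, choose them realizing $\|PP'\|$.

\subsection{Hyperbolic plans}

\begin{definition}
Fix an integer $T\geq1$. A \emph{plan} of length $n$ at $y\in M$ is a choice of types $Z_1,\dots,Z_{n-1}$. Its \emph{product} is
$$P=A_1Z_1A_2\cdots Z_{n-1}A_n\colon F(f^{-nT}y)\to F(y),$$
where $A_i=Df^T|F(f^{-iT}y)$ and $Z_i$ is evaluated at $f^{-iT}y$.
\end{definition}

\begin{proposition}[Hyperbolic plans]\label{p.plan}
Let $\Lambda$ be a compact invariant set carrying no expanding measure. Given $T$, there are $k,\ell_0\geq1$ with the following property. For each $\ell\geq\ell_0$, every point in some neighborhood of $\Lambda$ has a plan of length $k\ell$ whose product satisfies
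$$\sigma_2(P)\leq2^{-\ell}\quad\text{and}\quad\sigma_1(P)\geq2^{\ell}.$$
\end{proposition}

\begin{proof}
Choose $k$ such that $\gamma(1+\gamma)^{k-1}\geq 9$, and set $\varphi=\log\sigma_2(Df^{kT}|F)$. The function $\sigma_2$ is supermultiplicative. So an $f^{kT}$-invariant measure on $\Lambda$ with $\int\varphi>0$ would give an expanding measure on $\Lambda$. Consequently, for $\ell$ large, all the Birkhoff sums of length $\ell$ of $\varphi$ under $f^{kT}$ are at most $\ell$ on $\Lambda$.

Let $y\in\Lambda$. Group the maps $A_1,\dots,A_{k\ell}$ into $\ell$ consecutive blocks of $k$ maps, with products $B_1,\dots,B_\ell$. Inside each block, insert $k-1$ types one after the other, using the second inequality of \eqref{e.insert}. Between the blocks, insert types using the first inequality. Since $\|B_i\|=|\det B_i|/\sigma_2(B_i)$, we get
$$\|P\|\geq\big(\gamma(1+\gamma)^{k-1}\big)^\ell\prod_{i=1}^\ell\|B_i\|\geq 9^\ell e^{-\ell}\,|\det P|\geq3^\ell|\det P|.$$
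Thus $\sigma_2(P)\leq3^{-\ell}$, and the bound $2^{-\ell}$ holds near $\Lambda$ by continuity. The bound on $\sigma_1$ follows from $|\det P|\geq1$.
\end{proof}

\subsection{Record times}

A product may be much smaller than some of its partial products. The next lemma lets us stop at a time where this does not happen.

For a plan of length $n$ at $y$ and $0\leq j\leq nT$, let
$$P^{(j)}\colon F(f^{-nT}y)\to F(f^{j-nT}y)$$
be the composition of the first $j$ steps, including the types met on the way.

\begin{lemma}\label{l.record}
Let $T_0\geq1$ satisfy $T>6T_0\log(2L)/\chi$. Consider a plan of length $n$ with $\sigma_2(P)\leq1$. Then there is $j$, whose residue modulo $T$ lies in $[T_0,T-T_0]$, such that
\begin{itemize}
\item[--] $\|P^{(i)}\|\leq\|P^{(j)}\|$ for all $i\leq j$,
\item[--] $\sigma_1(P^{(j)})\geq e^{\chi nT/2}$ and $\sigma_2(P^{(j)})\leq\sigma_1(P^{(j)})^{1/2}$.
\end{itemize}
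\end{lemma}

\begin{proof}
Set $s_j=\log\|P^{(j)}\|$ and $s=s_{nT}$. Then $s_0=0$ and $s_{j+1}\leq s_j+\log(2L)$. Since $\sigma_2(P)\leq1$, we also have $s\geq\log|\det P|\geq\chi nT$.

The running maximum of $(s_j)$ has to climb from $2s/3$ to $s$. So there are at least $s/(3\log(2L))>2nT_0$ indices $j$ with $s_j=\max_{i\leq j}s_i\geq2s/3$. At most $2nT_0$ indices have a forbidden residue, so one of these $j$ is allowed. For it,
$$\sigma_1(P^{(j)})\,\sigma_2(P^{(j)})=|\det P^{(j)}|\leq|\det P|\leq e^s\leq\sigma_1(P^{(j)})^{3/2}.\qedhere$$
\end{proof}

\section{Realization along the leaves}\label{s.realize}

We now realize the types in balls of a small radius $r$, placed so that any plan can be followed from any leaf.

The radius $r$ is always chosen after all the other constants. The notations $O(r)$, $o(r)$ and $o(1)$ refer to $r\to0$ with those constants fixed. They are uniform in the points considered. Along a bounded number of iterates and at scale $O(r)$, we use charts in which $f$ is affine and $E,F$ are constant. The errors are $o(r)$ for positions and $o(1)$ for derivatives. We identify the fibers of $F$ over points at distance $O(r)$ by means of such charts.

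\subsection{The perturbation}

\begin{lemma}\label{l.centers}
Let $N\geq1$, and let $Q$ be large enough in terms of $f$ and $N$. Let $K$ be a compact set without periodic points of period at most $N$. For $r$ small, there is a finite set of points at distance $O(r)$ from $K$, called \emph{centers}, each labeled by a type, such that:
\begin{itemize}
\item[(a)] the sets $f^i(B(c,5r))$, for $c$ a center and $0\leq i\leq N$, are pairwise disjoint;
\item[(b)] each leaf disk of $f$ of radius $Qr/2$, centered in $K$, passes within $r/100$ of a center of each type;
\item[(c)] for each fixed $A\geq1$, the $Ar$-neighborhood of a leaf disk of $f$ of radius $AQr$ contains at most $CA^d$ centers.
\end{itemize}
\end{lemma}

\begin{proof}
For $x\in K$, let $S(x)$ be the leaf disk of radius $Qr/10$ centered at $x$. Call its $r/1000$-neighborhood the box of $x$. Choose a maximal family of points $x_i\in K$ with disjoint boxes. We will place one center of each type on each $S(x_i)$.

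At scale $O(r)$ the leaves are parallel, up to $o(r)$. Comparing volumes, the neighborhood in (c) meets at most $CA^d$ of the chosen boxes, which gives (c). The box of any $x\in K$ meets that of some $x_i$. Then $S(x_i)$ lies within $r/100$ of the leaf disk of radius $Qr/2$ centered at $x$, which gives (b).

To obtain (a), choose the centers successively. When we place a center on $S(x_i)$, the only obstructions come from previous centers within $10L^Nr$ of some $f^j(S(x_i))$ with $|j|\leq N$. By the volume comparison, their number is bounded in terms of $f$ and $N$ only. Each of them excludes a part of $S(x_i)$ of diameter at most $CL^{2N}r$. For $Q$ large, some choice remains. Finally, for $r$ small, each ball is disjoint from its own first $N$ iterates, by the assumption on $K$.
\end{proof}

At each center $c$, take a volume-preserving chart $(u,z)\in\mathbb R^2\times\mathbb R^{d-2}$, with uniform bounds. We require its derivative at $c$ to be an isometry that sends $F(c)$ to $\{z=0\}$ and $E(c)$ to $\{u=0\}$. The planes $\{z=\text{const}\}$ are called horizontal.

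Let $Z=\exp(\delta X)$ be the type of $c$, and let $H(u)$ be the quadratic Hamiltonian of the linear field $\delta X(c)$. Fix a bump function $\beta$ equal to $1$ on the ball of radius $1/2$ and supported in the ball of radius $3/4$. In each horizontal plane, take the time-one map of the Hamiltonian $\beta(u/r,z/r)H(u)$.

Doing this at all the centers defines a volume-preserving diffeomorphism $h$, supported in the balls $B(c,r)$. It preserves the coordinate $z$. On $B(c,r/4)$ one has $h^{-1}(u,z)=(Z(c)^{-1}u,z)$. We set
$$g_r=h\circ f.$$
Then $d_{C^1}(g_r,f)\leq C\delta$ and $d_{C^0}(g_r,f)=O(r)$. We assume $\delta$ small enough that the $2C\delta$-neighborhood of $f$ lies in $\cU$.

\emph{From now on, $g\in\Diff^1_m(M)$ is any diffeomorphism with $d_{C^1}(g,g_r)<r^2$.} Its splitting has two properties.
\begin{itemize}
\item[(P1)] The angle between $F_g$ and $F$ is $o(1)$.
\item[(P2)] On each ball $B(c,4r)$, the angle between $E_g$ and $E(c)$ is at most $Ce^{-\chi N}+o(1)$.
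\end{itemize}
For (P1), $h$ preserves the horizontal planes, so $F$ is invariant under $Dg$ up to $o(1)$; one concludes by domination. For (P2), property (a) shows that $g_r^N=f^N$ on $B(c,5r)$; one then pulls back $E_g$ and uses \eqref{e.rates}.

\subsection{Selection of a past}

A leaf disk $J$ of $g$ is \emph{free} if it has radius $r/100$ and if, for $1\leq j\leq N$, the set $g^{-j}(J)$ is at distance more than $2r$ from all the centers. By (a), any leaf disk of radius $r/100$ contained in a ball $B(c,3r)$ is free.

Fix an integer $\kappa>\max(2,\,6\log(2L)/\chi)$ and set
\begin{equation}\label{e.T}
T_0=\lceil 3\chi^{-1}\log Q\rceil,\qquad T=\kappa T_0.
\end{equation}

\begin{proposition}[Selection]\label{p.select}
Assume that $N$ is large, then that $Q$ is large, and then that $r$ is small. Let $V$ be an open set, independent of $r$, whose closure lies in the interior of $K$. Let $Y\subset V$ be a $g$-invariant saturated set and $J\subset Y$ a free disk.

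For any $t\in\{T_0,\dots,T\}$ and any type $Z$, there are a center $c$ of type $Z$ and a free disk
$$J'\subset g^{-t}(J)\cap B(c,r/20)$$
such that $g^i(J')$ is at distance more than $2r$ from all the centers for $0<i<t$.
\end{proposition}

\begin{proof}
Set $J_1=g_r^{-1}(J)$ and $J_j=f^{-(j-1)}(J_1)$. Use affine charts along a backward $f$-orbit. The projection of $J$ to $E$ contains a ball of radius $r/200$. Hence, up to the negligible errors described above, $J_j$ contains a graph over an ellipsoid $\cE_j\subset E$, and $f^{-1}$ maps $\cE_j$ affinely onto $\cE_{j+1}$. By \eqref{e.rates}:
\begin{itemize}
\item[--] the semi-axes of $\cE_j$ are at least $e^{\chi j}r/200$;
\item[--] the graph over $\cE_j$ has Lipschitz constant at most $Ce^{-\chi j}$;
\item[--] the map $\cE_t\to\cE_j$ contracts distances by at least the factor $e^{-\chi(t-j)}$.
\end{itemize}

For $N<j<t-N$, call $z\in\cE_t$ \emph{$j$-bad} if some point of $\cE_t$ within $Qr$ of $z$ corresponds to a point of $J_j$ within $3r$ of a center. We estimate the proportion of $j$-bad points.

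Set $a_j=r\min(Q,e^{\chi j})$. One can cover $\cE_j$ by at most $C\operatorname{vol}(\cE_j)/a_j^{d-2}$ balls of radius $a_j$. Over each of them the graph varies by at most $Cr$. By (c), it then comes within $3r$ of at most $C$ centers. Each such center accounts for bad points whose images in $\cE_j$ lie in a ball of radius $b_j=4r+Qre^{-\chi(t-j)}$. The proportion of $j$-bad points is thus at most $C(b_j/a_j)^{d-2}$. As it is also at most $1$, it is bounded by
$$C\,\frac{b_j}{a_j}\leq C\big(1+Qe^{-\chi(t-j)}\big)\big(Q^{-1}+e^{-\chi j}\big).$$
Summing over $N<j<t-N$, the proportion of bad points is at most
$$C\big(e^{-\chi N}+TQ^{-1}+TQe^{-\chi T_0}\big).$$
By \eqref{e.T}, this is smaller than $2^{-(d-2)}$ when $N$ and then $Q$ are large.

So we can choose a point $z$ that is not bad, in the ellipsoid concentric with $\cE_t$ and of half its size. The ball of radius $Qr$ around $z$ is contained in $\cE_t$. The graph over this ball has Lipschitz constant at most $CQ^{-3}$, so it lies within $r/200$ of a leaf disk of $f$. It is at distance $O(r)$ from $Y$, hence inside $K$. By (b), its part over the ball of radius $Qr/2+r$ passes within $r/50$ of a center $c$ of type $Z$.

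Consider the points of this graph that lie in $B(c,r/10)$, and their images in $J_j$ for $1\leq j<t$. For $N<j<t-N$, these images are at distance more than $3r$ from all the centers, by the choice of $z$. For $t-N\leq j<t$, the same holds by (a). For $j\leq N$, they avoid the support of $h$ because $J$ is free.

These orbit segments are therefore orbit segments of $g_r$. The corresponding orbit segments of $g$ are $o(r)$-close to them. Hence $g^{-t}(J)$ contains a leaf disk $J'$ of radius $r/100$ inside $B(c,r/20)$, with the required property. It is free by (a).
\end{proof}

The output of Proposition~\ref{p.select} is again a free disk, so the proposition can be iterated. At each step one may choose the time and the type at will.

\section{Periodic points in saturated sets}\label{s.periodic}

The following perturbation result is the core of the proof.

\begin{theorem}[Periodic points]\label{t.periodic}
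Let $f\in\cD$, and let $\Lambda$ be a compact invariant set with no periodic point and no expanding measure. For any $\varepsilon>0$, there are a neighborhood $V$ of $\Lambda$ and diffeomorphisms $g_r\in\Diff^1_m(M)$, defined for small $r>0$, such that:
\begin{itemize}
\item[--] $d_{C^1}(g_r,f)<\varepsilon$, and $g_r\to f$ uniformly as $r\to0$;
\item[--] if $d_{C^1}(g,g_r)<r^2$, then every compact $g$-invariant saturated set $Y\subset V$ that contains a transverse continuum of diameter $\Delta$ also contains a periodic point.
\end{itemize}
One can require that $g_r=f$ outside any given neighborhood of $\Lambda$.
\end{theorem}

\begin{proof}
\noindent{\it Step 1. The constants.}
We make the following choices, in this order.
\begin{enumerate}
\item We choose $\delta$ small in terms of $\varepsilon$. Lemma~\ref{l.types} gives $\gamma$, and we set $\eta=10^{-7}\gamma^2$.
\item We choose $N$, and then $Q,T_0,T$, as in Proposition~\ref{p.select}. We take $N$ large enough that the angle in (P2) is less than $\eta/2$.
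\item Proposition~\ref{p.plan} gives $k$ and $\ell_0$. We choose $\ell\geq\ell_0$ large in terms of $\gamma$, and set $n=k\ell$.
\item We choose $\ell'\geq\ell$ large in terms of all the preceding constants, and set $n'=k\ell'$.
\item We choose an open neighborhood $V$ of $\Lambda$ on which Proposition~\ref{p.plan} applies to both $\ell$ and $\ell'$. We choose a compact neighborhood $K$ of $\overline V$ without periodic points of period at most $N$. Both can be arbitrarily close to $\Lambda$.
\end{enumerate}
For $r$ small, let $g_r$ be the diffeomorphism of Section~\ref{s.realize}. Consider $g$ and $Y$ as in the statement, and a transverse continuum $\Gamma\subset Y$ of diameter $\Delta$.

\medbreak
\noindent{\it Step 2. Moving the continuum to a record time.}
Pick $y_0\in\Gamma$. If the leaf disk of radius $r/100$ centered at $y_0$ is not free, then one of its first $N$ backward iterates comes within $2r$ of a center. In all cases there are $i\leq N$ and a free disk $J_*$ in the leaf of $g^{-i}(y_0)$, at distance $O(r)$ from this point. Let $y_*\in J_*$.

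Take the plan of length $n'$ at $y_*$ given by Proposition~\ref{p.plan}, and the integer $j$ given by Lemma~\ref{l.record}. Set
$$P_0=P^{(j)},\qquad e=e(P_0),\qquad s=n'T-j\geq T_0.$$
Apply Lemma~\ref{l.types} to $e$ and a unit form vanishing on $e$. This gives a type $Z_0$ such that the lines spanned by $e$ and $Z_0e$ make an angle at least $\gamma/2$.

The integer $s$ is a sum of integers in $[T_0,T]$. Repeated use of Proposition~\ref{p.select} thus gives a center $c$ of type $Z_0$ and a point
$$w\in g^{-s}(J_*)\cap B(c,r/20).$$
The center $c$ is at distance $O(r)$ from $f^{-s}(y_*)$. Let $\Pi$ be the horizontal plane through $w$ in the chart at $c$.

We claim that $Y\cap\Pi$ contains a continuum through $w$ that leaves $B(w,r)$. Let $A$ be a large constant, and let $\Gamma_0\subset\Gamma$ be a subcontinuum of diameter $Ar$ containing $y_0$. The set $g^{-i-s}(\Gamma_0)$ is at distance $O(r)$ from $w$. Project it to $\Pi$ along the leaves. Since $Y$ is saturated, this gives a continuum in $Y\cap\Pi$, and it contains $w$.

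Suppose that this projection were contained in $B(w,r)$. Then the local leaf of each point of $\Gamma_0$ would pass within $A'r$ of $y_0$, where $A'$ does not depend on $A$ or $r$. As $\Gamma_0$ is transverse, its diameter would be at most $CA'r$. This is false for $A$ large, which proves the claim.

Set $\rho=10^{-4}\gamma r$. Passing to a subcontinuum, we obtain a continuum $\Gamma'\subset Y\cap\Pi$ with two properties. It is contained in the closed disk of radius $\rho$ around $w$, and it joins $w$ to a point $w'$ of the boundary of that disk.

\medbreak
\noindent{\it Step 3. Hyperbolic pasts.}
Let $J\subset Y$ be a leaf disk of radius $r/100$, contained either in $B(c,r/10)$ or in $B(c,3r)\setminus B(c,2r)$. In both cases it is free. Set $W_0=Z_0$ in the first case and $W_0=\mathrm{Id}$ in the second.

We apply Proposition~\ref{p.select} infinitely many times, starting from $J$. Set $\tau_0=0$ and $\tau_i=j+(i-1)nT$ for $i\geq1$.

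Between the times $0$ and $-\tau_1$ we follow $P_0$ backward. This means that we select balls at the times, and with the types, at which $P_0$ inserts them. The first interval has length $j\bmod T$ and the others have length $T$, so all of them lie in $[T_0,T]$.

Between the times $-\tau_i$ and $-\tau_{i+1}$, for $i\geq1$, we follow in the same way a plan of length $n$ given by Proposition~\ref{p.plan}. Call its product $P_i$. We base this plan at the time $-\tau_i$ iterate of any point of the disk selected at time $-\tau_{i-1}$. That base point belongs to $Y$ and is $O(r)$-close to the disk to be selected at time $-\tau_i$. In particular, $P_i$ is known before this selection is made.

At the time $-\tau_i$ itself, we select a ball whose type $W_i$ is given by Lemma~\ref{l.types} and satisfies
\begin{equation}\label{e.junction}
|\xi(P_{i-1})(W_i\,e(P_i))|\geq\gamma.
\end{equation}

The selected disks define nested compact subsets of $J$. Let $x$ be a point of their intersection. Call a backward orbit \emph{guided} if it stays within $r/100$ of the backward orbit of $x$. At the selection times, a guided orbit lies in the part of a ball where $h^{-1}$ is linear. At all other negative times it avoids the support of $h$.

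By (P1), along a guided orbit the derivative on $F_g$ from time $-\tau_{i+1}$ to time $-\tau_i$ is equal to $W_iP_i$ up to $o(1)$. This is uniform in $i\geq0$, and the same holds for the partial products.

At time $-\tau_{i+1}$, define the cone
$$\cK_i=\big\{v\in F_g:\ |\xi(P_i)(v)|\geq\tfrac\gamma4\|v\|\big\}.$$
For $i\geq1$ we have $\sigma_1(P_i)\geq2^\ell$ and $\sigma_2(P_i)\leq2^{-\ell}$. Since $\ell$ is large, \eqref{e.svd} and \eqref{e.junction} give the following along any guided orbit.
\begin{itemize}
\item[--] A vector of $\cK_i$ is at least doubled by time $-\tau_i$. Its image is nearly parallel to $W_ie(P_i)$, and hence belongs to $\cK_{i-1}$.
\item[--] A vector of $F_g$ outside $\cK_{i-1}$ makes an angle at least $\gamma/4$ with the line of $W_ie(P_i)$. So its preimage at time $-\tau_{i+1}$ is at least twice as long, and it lies outside $\cK_i$.
\end{itemize}
Along the past of $x$, the bundle $F_g$ therefore contains a uniformly expanded invariant line and a uniformly contracted one. These estimates pass to the limit. Since $E_g$ is uniformly contracted, the $\alpha$-limit set of $x$ is hyperbolic, with a one-dimensional unstable bundle. Thus (H2) applies to $x$.

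\medbreak
\noindent{\it Step 4. The unstable curve is almost straight.}
Let $v_0$ be tangent to $W^u(x)$ at a point whose backward orbit is guided, and denote its backward iterates by $v_{-t}$. They belong to $F_g$ and tend to zero. By the second property of the cones, $v_{-\tau_{i+1}}\in\cK_i$ for all $i\geq0$.

Write $\sigma=\sigma_1(P_0)$. From $v_{-j}\in\cK_0$ we get $\|v_0\|\geq\frac\gamma8\sigma\|v_{-j}\|$. Since $j$ is a record time,
$$\|v_{-t}\|\leq2\sigma\|v_{-j}\|\leq\frac{16}\gamma\|v_0\|\qquad\text{for }0\leq t\leq j.$$
For $t>j$, the first property of the cones gives $\|v_{-t}\|\leq L^{nT}\|v_{-j}\|$. This is at most $\|v_0\|$, because $\sigma\geq e^{\chi n'T/2}$ and $\ell'$ is large.

Consider an arc of $W^u(x)$ that starts at $x$ and has length at most $5\rho$. If all its points are guided, then all its backward iterates have length at most $80\rho/\gamma=r/125$, which is strictly less than $r/100$. By continuity, the whole arc $I\subset W^u(x)$ of length $5\rho$ on each side of $x$ consists of guided points.

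Finally, $\sigma_2(P_0)/\sigma_1(P_0)\leq\sigma^{-1/2}$ is as small as we wish. By \eqref{e.svd}, the arc $I$ is everywhere tangent to the horizontal direction $W_0e$, up to an angle less than $\eta$.

\medbreak
\noindent{\it Step 5. The crossing.}
One of the two lines spanned by $e$ and $Z_0e$ makes an angle at least $\gamma/4$ with $w'-w$. Call it $D$, and let $\zeta$ be a unit linear form on horizontal vectors that vanishes on $D$. Then $|\zeta(w'-w)|\geq\gamma\rho/5$. As $\Gamma'$ is connected, it contains a point $y$ with
$$\zeta(y-w)=\tfrac12\,\zeta(w'-w).$$

In the leaf of $y$, choose a disk $J$ as in Step 3, in the position for which $W_0e$ spans $D$. Steps 3 and 4 give a point $x\in J$ and an arc $I\subset W^u(x)$.

Project $I$ to $\Pi$ along the leaves. By (P2) and Step 4, the projection passes through $y$ and stays within $10\eta r\leq\gamma\rho/100$ of the line $y+D$. Its endpoints are more than $4\rho$ away from $y$, on opposite sides in the direction $D$.

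By (H2), there is an arc $I'$, in the unstable manifold of a periodic point $q$, whose projection is arbitrarily close to that of $I$. This projection runs through the strip $|\zeta(\,\cdot-y)|<\gamma\rho/20$, from one side of the disk of radius $\rho$ around $w$ to the other. The continuum $\Gamma'$ lies in this disk and contains the points $w,w'$, which are on opposite sides of the strip. Hence the projection of $I'$ meets $\Gamma'$.

Since $Y$ is saturated, it meets $W^u(q)$. Since $Y$ is closed and invariant, it contains $q$.
\end{proof}

\section{Proof of Theorems \ref{t.main} and \ref{t.codim}}

We first combine Theorem~\ref{t.periodic} with the criterion of Section~\ref{s.exceptional}.

\begin{proposition}\label{p.dense}
The stably Bernoulli diffeomorphisms are dense in $\cD^+$.
\end{proposition}

\begin{proof}
It is enough to approximate a diffeomorphism $f\in\cD^+\cap\cR$. Fix $\cO$, $\cU$ and $\Delta$ as in Sections~\ref{s.prelim} and~\ref{s.exceptional}, and let $\varepsilon>0$ be small. If $B(f)$ is empty, Proposition~\ref{p.criterion} applies to $f$ itself.

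Otherwise, Lemma~\ref{l.generic} allows us to apply Theorem~\ref{t.periodic} to $\Lambda=B(f)$. We obtain $V$ and the maps $g_r$, which we require to coincide with $f$ near $\cO$. For each small $r$, choose $f_r\in\cR$ with $d_{C^1}(f_r,g_r)<r^2$. By Lemma~\ref{l.C0}, $B(f_r)\subset V$ when $r$ is small enough.

The set $B(f_r)$ is compact, invariant and saturated. By Lemma~\ref{l.generic} it contains no periodic point. By Theorem~\ref{t.periodic} it therefore contains no transverse continuum of diameter $\Delta$. Proposition~\ref{p.criterion} shows that $f_r$ is stably Bernoulli, and $f_r$ is $2\varepsilon$-close to $f$.
\end{proof}

Being stably Bernoulli is an open condition, invariant under inversion. So only density remains to be proved in the two theorems.

We will use the following standard fact. For a conservative diffeomorphism, a one-dimensional extremal bundle of a dominated splitting is uniformly contracted or expanded. Indeed, for every ergodic measure, its exponent is separated from the others by a uniform gap, and the sum of all the exponents is zero.

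\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $f\in\cR$ have a dominated splitting. One of its bundles is one-dimensional, so $m$ has a non-zero exponent. Property (G2) gives a dominated splitting $E^-\oplus E^+$.

Replacing $f$ by $f^{-1}$ if necessary, we may assume that $\dim E^-=1$. Then $E^-$ is uniformly contracted, and both exponents of $m$ along $F=E^+$ are positive. The quantity $\frac1n\int\log\sigma_2(Df^n|F)\,dm$ converges to the smaller of these two exponents. Hence $f\in\cD^+$, and Proposition~\ref{p.dense} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.codim}]
Let $f\in\cD\cap\cR$. Property (G2) gives a dominated splitting $E^-\oplus E^+$ with $E\subset E^-$. If $E^+=F$, then $f\in\cD^+$ and we conclude as before.

Otherwise $E^+$ is one-dimensional, hence uniformly expanded. The splitting $E\oplus(E^-\cap F)\oplus E^+$ is then partially hyperbolic. In this case the result is known: by \cite{ACW2}, a $C^1$-open and dense set of partially hyperbolic conservative $C^2$-diffeomorphisms is Bernoulli.
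\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
Stably ergodic smooth diffeomorphisms have a dominated splitting \cite{AM}, and smooth diffeomorphisms are dense \cite{A}. With Theorem~\ref{t.main}, this proves the first item.

By Theorem~\ref{t.main}, the diffeomorphisms that have a dominated splitting and are not stably Bernoulli form a nowhere dense set. The second item then follows from (G2).
\end{proof}

\begin{thebibliography}{ACW3}\small

\bibitem[AC]{AC} F. Abdenur, S. Crovisier, Transitivity and topological mixing for $C^1$ diffeomorphisms, in \emph{Essays in mathematics and its applications}, Springer, 2012.

\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti, M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, \emph{Invent. Math.} 140 (2000).

\bibitem[AM]{AM} A. Arbieto, C. Matheus, A pasting lemma and some applications for conservative systems, \emph{Ergodic Theory Dynam. Systems} 27 (2007).

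\bibitem[A]{A} A. Avila, On the regularization of conservative maps, \emph{Acta Math.} 205 (2010).

\bibitem[ACW1]{ACW1} A. Avila, S. Crovisier, A. Wilkinson, Diffeomorphisms with positive metric entropy, \emph{Publ. Math. IH\'ES} 124 (2016).

\bibitem[ACW2]{ACW2} A. Avila, S. Crovisier, A. Wilkinson, $C^1$ density of stable ergodicity, \emph{Adv. Math.} 379 (2021).

\bibitem[ACW3]{ACW3} A. Avila, S. Crovisier, A. Wilkinson, Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms, preprint (2025).

\bibitem[BB]{BB} J. Bochi, C. Bonatti, Perturbation of the Lyapunov spectra of periodic orbits, \emph{Proc. London Math. Soc.} 105 (2012).

\bibitem[BC]{BC} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004).

\bibitem[BDP]{BDP} C. Bonatti, L. J. D\'iaz, E. Pujals, A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources, \emph{Ann. of Math.} 158 (2003).

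\bibitem[BMVW]{BMVW} C. Bonatti, C. Matheus, M. Viana, A. Wilkinson, Abundance of stable ergodicity, \emph{Comment. Math. Helv.} 79 (2004).

\bibitem[BV]{BV} C. Bonatti, M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly contracting, \emph{Israel J. Math.} 115 (2000).

\bibitem[BCF]{BCF} J. Buzzi, S. Crovisier, T. Fisher, Local perturbations of conservative $C^1$ diffeomorphisms, arXiv:1612.06914.

\bibitem[C]{C} S. Crovisier, Partial hyperbolicity far from homoclinic bifurcations, \emph{Adv. Math.} 226 (2011); arXiv:0809.4965.

\bibitem[CP]{CP} S. Crovisier, R. Potrie, Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms, arXiv:2607.04496.

\bibitem[DW]{DW} D. Dolgopyat, A. Wilkinson, Stable accessibility is $C^1$ dense, \emph{Ast\'erisque} 287 (2003).

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms I, \emph{Ann. of Math.} 122 (1985).

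\bibitem[NOR]{NOR} G. N\'u\~nez, D. Obata, J. Rodriguez Hertz, New examples of stably ergodic diffeomorphisms in dimension 3, \emph{Nonlinearity} 34 (2021).

\bibitem[NR]{NR} G. N\'u\~nez, J. Rodriguez Hertz, Minimality and stable Bernoulliness in dimension 3, \emph{Discrete Contin. Dyn. Syst.} 40 (2020).

\bibitem[O]{O} D. Obata, On the stable ergodicity of diffeomorphisms with dominated splitting, \emph{Nonlinearity} 32 (2019).

\bibitem[P]{P} Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).

\bibitem[PS]{PS} E. Pujals, M. Sambarino, A sufficient condition for robustly minimal foliations, \emph{Ergodic Theory Dynam. Systems} 26 (2006).

\bibitem[R]{R} R. C. Robinson, Generic properties of conservative systems, \emph{Amer. J. Math.} 92 (1970).

\bibitem[RRTU]{RRTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, New criteria for ergodicity and nonuniform hyperbolicity, \emph{Duke Math. J.} 160 (2011).

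\bibitem[T]{T} A. Tahzibi, Stably ergodic diffeomorphisms which are not partially hyperbolic, \emph{Israel J. Math.} 142 (2004).

\bibitem[WX]{WX} L. Wen, Z. Xia, $C^1$ connecting lemmas, \emph{Trans. Amer. Math. Soc.} 352 (2000).

\end{thebibliography}

\end{document}
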